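\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\ls}{\mathcal{L}}
\newcommand{\Osh}{\mathcal{O}}
\newcommand{\Esh}{\mathcal{E}}
\newcommand{\Fsh}{\mathcal{F}}
\newcommand{\Gsh}{\mathcal{G}}
\newcommand{\Vsh}{\mathcal{V}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title[Segre-Veronese embeddings of large total degree]{Secant varieties of Segre-Veronese\\ embeddings of large total degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all but finitely many multi-degrees, we determine the dimension of every secant variety of a Segre-Veronese variety with factors of arbitrary dimensions, unless the variety is the product of a line and a variety of total degree at most three. The only defective cases are the unbalanced ones.
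\end{abstract}
\maketitle

\section*{Introduction}

The Alexander-Hirschowitz theorem \cite{AH} computes the number of conditions that general double points impose on hypersurfaces of $\pp^n$. The same problem on a product of projective spaces amounts to classifying the defective Segre-Veronese varieties, and it is open. Laface and Postinghel \cite{LP} solved it for products of lines, starting from \cite{CGG3}. For factors of arbitrary dimensions there are no defects when all degrees are at least three, by \cite{GO,ABGO}; see also \cite{Ba}.

Linear and quadratic factors are the main obstacle. In their presence the best general result is that of Blomenhofer and Casarotti \cite{BC}, which improves \cite{LMR} and leaves about $2\dim X$ secant varieties of $X$ undecided. Even a single linear factor leaves a gap \cite[Theorem 1.2]{ABGO}, and for Segre varieties the classification is the conjecture of \cite{AOP}. A linear factor that is very large compared with the others always produces defects, which are called \emph{unbalanced} \cite{CGG1,CGG2}. Abo, Brambilla, Galuppi and Oneto ask in \cite{ABGO} whether these are the only defects when there are at least five factors.

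In this paper we show that the answer is yes for all but finitely many multi-degrees, with no restriction on the dimensions of the factors. More generally, only unbalanced defects occur once the total degree exceeds an absolute constant, unless the variety is the product of a line and a variety of total degree at most three. Some exclusion of this kind is necessary. Our constant is explicit but very large, so we do not settle the question for small multi-degrees.

The main construction replaces the degeneration to a union of two varieties used in \cite{LP} with a degeneration to a scroll over a cuspidal cubic. On the product of this scroll and a projective space, the sections singular at given points are the sections of a tensor product of two semistable bundles. Since the curve has genus one, their number is the expected one, and no divisibility condition arises. This treats a large linear factor. In the other cases we let double points collide, as in \cite{Ga,GO}, so that some limit conditions depend linearly on free parameters. Rado's theorem then turns two approximate counts into an exact one.

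Section 1 fixes the notation and Section 2 states the results. The degenerations are constructed in Section 3, and the limit systems are studied in Section 4. Section 5 contains the proof. Section 6 describes the special systems and the cases left open.

\section{Notation}

We work over $\cc$. Let $X=\pp^{n_1}\times\dots\times\pp^{n_r}$ be embedded in multi-degree $(d_1,\dots,d_r)$, with all $n_i,d_i\geq1$. Its \emph{total degree} is $\sum d_i$. Write $U_X$ for the space of forms of this multi-degree, often viewed as polynomials in affine coordinates, and put
\[
 N:=\dim U_X,\qquad D:=\dim X+1,\qquad c:=100r.
\]
Let $\ls:=\ls_X(2^s)$ be the linear system of forms singular at $s$ general points. It is \emph{non-special} if $\dim\ls=\max\{N-sD,0\}-1$, and \emph{special} otherwise. If $\ls$ is non-special for $s=\lfloor N/D\rfloor$ and $s=\lceil N/D\rceil$, then it is so for all $s$. We call these two values \emph{critical}.

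We use two facts without comment. General simple points impose independent conditions on a linear system until it becomes empty. The rank of a set of conditions can only drop when the points are specialized, or when the space of functions is replaced by a \emph{degeneration}, that is, by a limit of its pull-backs under local analytic isomorphisms.

For $e\leq d$ we have $\binom{a+d}{d}\geq\binom{a+e}{e}\frac{d+1}{e+1}$. Hence
\begin{equation}\label{size}
 N\geq\frac{n_i^{e}}{(e+1)!}\prod_{j=1}^r(d_j+1)\qquad\text{whenever }e\leq d_i.
\end{equation}

Suppose that $X=\pp^{m-1}\times Y$, and put $n:=\dim Y$ and $u:=\dim U_Y$. If the first factor is linear, the problem has the following form. Fix $s\leq u$ general points $y_i\in Y$, and let $P\subseteq U_Y$ be the space of forms vanishing at them, of dimension $p:=u-s$. For $k\leq s$ and general $v_1,\dots,v_k\in\cc^m$ define
\[
 \Phi_{m,k}:P^{\oplus m}\to\bigoplus_{i=1}^kT^*_{y_i}Y,\qquad
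 (f_\nu)\mapsto\Big(\sum_\nu v_{i\nu}\,df_\nu(y_i)\Big)_i.
\]
Then $\ls=\pp(\ker\Phi_{m,s})$ and $N-sD=mp-sn$.

\section{The classification Theorem}

\begin{theorem}\label{main}
Assume one of the following.
\begin{itemize}
\item[(A)] For some $i$ we have $d_i\geq(100r)^7$, and either $n_i\geq2$ or $\sum_{j\neq i}d_j\geq4$.
\item[(B)] $r\geq900$.
\end{itemize}
Then $\ls_X(2^s)$ is special if and only if $X=\pp^{m-1}\times Y$, with the first factor of degree one, and
\begin{equation}\label{range}
 u-n<s<\min\{m,u\}.
\end{equation}
In this case $\dim\ls=(m-s)(u-s)-1$.
\end{theorem}

We call $X$ \emph{unbalanced} if \eqref{range} holds for some linear factor and some $s$. By Terracini's Lemma, the $s$-secant variety $\mathrm S_s(X)\subseteq\pp^{N-1}$ has codimension $\dim\ls+1$. Thus it is \emph{defective}, of dimension less than $\min\{sD,N\}-1$, exactly when $\ls$ is special. Since $900\cdot90000^7<10^{38}$, we obtain the following.

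\begin{theorem}\label{secant}
Let $X$ have total degree at least $10^{38}$, and assume that it is not the product of a line and a Segre-Veronese variety of total degree at most three. Then the defective secant varieties of $X$ are exactly those in the range \eqref{range}.

In particular, outside finitely many multi-degrees, a Segre-Veronese variety with at least five factors is defective if and only if it is unbalanced.
\end{theorem}

If such an $X$ is not unbalanced, the general partially symmetric tensor therefore has rank $\lceil N/D\rceil$. By \cite[Theorem 1.5]{MM}, a smooth non-linear variety with $(s+1)D\leq N$ and $\mathrm S_{s+1}$ non-defective is $s$-identifiable. So the general tensor of rank $s\leq N/D-1$ has a unique decomposition.

In Sections 3 and 5 we assume (A) or (B). In case (B) put $g:=\lfloor r/7\rfloor$, so that $2^g\geq c^7$. In both cases $\prod(d_j+1)\geq c^7$. If $Y$ is obtained from $X$ by deleting factors of total degree at most two, then \eqref{size} for $Y$ gives
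\begin{equation}\label{big}
 \dim U_Y\geq c^6\dim Y.
\end{equation}

\section{The degeneration technique}

\subsection{Full curves}
Let $\Gamma\subset Y$ be a curve germ with ideal $I$, either smooth or an ordinary plane cusp, and let $\tau$ be a parameter on its normalization. Let $A_\ell$ be the quotient of $\Osh_\Gamma$ by the functions of order greater than $\ell$ in $\tau$. We say that $\Gamma$ is \emph{$\ell$-full} if the maps
\[
 U_Y\to A_\ell,\qquad U_Y\cap I\to I/I^2\otimes A_\ell
\]
are onto.

\begin{lemma}\label{full}
If $Y$ is $X$, or $X$ without a linear factor, then $Y$ has a $c^6$-full cusp. If $Y$ is $X$ without a quadratic factor, then $Y$ has a $c^6$-full smooth germ. In case (B) these germs are constant in all but $3g$ factors.
\end{lemma}

\begin{proof}
It is enough to find generators $f$ of $I$ and, for $f=1$ and for each generator, polynomials $h$ that span $A_{c^6}$ and satisfy $fh\in U_Y$. All affine coordinates not mentioned below are zero on $\Gamma$, and they are among the generators.

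In case (A), let $\xi$ be a coordinate of the $i$-th factor. The smooth germ is the $\xi$-axis. If $n_i\geq2$, take a second coordinate $\eta$ of that factor and the cusp $\xi=\tau^2$, $\eta=\tau^3$. In both cases monomials in the chosen coordinates serve as multipliers.

If $n_i=1$, choose coordinates $\eta_1,\eta_2,\eta_3$ of other factors, with repetitions allowed, such that $\eta_1\eta_2\eta_3\in U_Y$. Take the cusp $\xi=\tau^2$, $\eta_1=\eta_2=\eta_3=\tau^3$. The remaining generators are
\[
 \eta_1-\eta_2,\qquad \eta_1-\eta_3,\qquad \eta_1\eta_2-\xi^3.
\]
Each generator can be multiplied by $\xi^a$ and $\xi^a\eta_j$, for $a\leq c^6$ and a suitable $j$.

In case (B), choose three disjoint groups of $g$ factors, and one coordinate in each of these factors. In each group set these coordinates equal to $\tau,\tau^2,\tau^4,\dots,\tau^{2^{g-1}}$; for the cusp, replace $\tau$ by $\tau^3$ in the first place. The square-free monomials of any one group span $A_{c^6}$. Write $y_a,y'_a,y''_a$ for the three coordinates equal to $\tau^a$. The remaining generators are $y_a-y'_a$, $y_a-y''_a$, $y_{2a}-y_ay'_a$ and, for the cusp, $y_3y'_3-y_2y_4$. Every generator misses one of the groups, which supplies its multipliers.
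\end{proof}

\subsection{Degeneration to a scroll over a cuspidal cubic}\label{ribbons}
Let $\Gamma\subset Y$ be a cusp, and $n=\dim Y$. Choose local coordinates $\xi,\eta,x_3,\dots,x_n$ such that $I=(x_2,\dots,x_n)$, where $x_2=\eta^2-\xi^3$. Given $j\geq1$, choose
\[
 \ell\in\{2j+8,2j+9\},\qquad j_2,\dots,j_n\in\{j,j+1\}.
\]
Give $\xi,\eta,x_l$ the weights $2,3,w_l:=\ell-j_l$. Let $J$ be the ideal generated by the monomials in $\xi,\eta,x_2,\dots,x_n$ of weight greater than $\ell$. We call the scheme $R$ defined by $J$ a \emph{ribbon of order $j$}. Since $I^2\subseteq J$, the map $U_Y\to\Osh_R$ is onto if $\Gamma$ is $\ell$-full.

Near a point with $\tau\neq0$, make the substitution
\[
 \xi=\epsilon^2\tau^2,\qquad
 \eta=\epsilon^3(\tau^6+\epsilon^{w_2-6}\bar x_2)^{1/2},\qquad
 x_l=\epsilon^{w_l}\bar x_l,
\]
and note that $w_2>6$. Elements of $J$ have order greater than $\ell$ in $\epsilon$. The monomials $\xi^a\eta^b$ and $x_l\xi^a\eta^b$ with $b\leq1$ and weight at most $\ell$ span $\Osh_R$. Their leading coefficients are
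\begin{equation}\label{cusp}
 \tau^a\quad(0\leq a\leq\ell,\ a\neq1),\qquad
 \bar x_l\tau^a\quad(0\leq a\leq j_l,\ a\neq1),
\end{equation}
so they form a basis. Hence $R$ has length $\ell+\sum j_l$. Every $\omega\geq n+9$ is the length of a ribbon, whose order is the largest $j$ with $j(n+1)+8\leq\omega$.

Let $E$ be the projective cuspidal cubic. The functions \eqref{cusp} are a basis of the tautological linear system of the scroll $\pp(\Vsh)\to E$, where
\[
 \Vsh=\Osh_E(\ell\cdot\infty)\oplus\bigoplus_{l=2}^n\Osh_E(j_l\cdot\infty).
\]
We have proved the following.

\begin{lemma}\label{limit}
A subspace of $U_Y$ that maps isomorphically to $\Osh_R$ tends to $H^0(\Vsh)$ as $\epsilon\to0$.
\end{lemma}

\subsection{Degeneration to a rational scroll}

\begin{lemma}\label{scroll}
Suppose that $Y$ has a $(2j+2)$-full smooth germ, and let $a_2,\dots,a_n\in\{j,j+1\}$. Then a sequence of degenerations takes $U_Y$ to
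\[
 \cc[t]_{<a_1}\oplus\bigoplus_{l=2}^nx_l\,\cc[t]_{<a_l},\qquad a_1=u-\sum_{l\geq2}a_l\geq2j+2.
\]
\end{lemma}

\begin{proof}
For $\ell\geq2j+2$, let $S_\ell$ be the displayed space with $\ell$ in place of $a_1$. Give $t$ weight $1$ and $x_l$ weight $w_l=\ell-a_l$. Then $S_\ell$ consists of all polynomials of weight less than $\ell$. Take local coordinates in which the germ is the $t$-axis, and let $\ell=2j+2$. By fullness, passing to the terms of lowest weight degenerates $U_Y$ to a space of polynomials containing $S_\ell$.

Now let $U$ be any space of polynomials that properly contains some $S_\ell$. Consider the connected solvable group generated by the diagonal torus, the translations of $t$, and the substitutions $x_l\mapsto x_l+\sigma(t)$ with $\deg\sigma\leq w_l$. It preserves $S_\ell$. By Borel's theorem, the closure of the orbit of $U$ in a Grassmannian has a fixed point $U'\supsetneq S_\ell$. The space $U'$ is spanned by monomials and is stable under $\partial_t$ and $t^{w_l}\partial_{x_l}$. It contains a monomial of some weight $\lambda\geq\ell$, hence $t^\lambda$, hence $t^\ell$. So $U'\supseteq S_{\ell+1}$, and we repeat the argument.
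\end{proof}

\subsection{Two counting lemmas}
The first lemma is the stationarity argument of \cite[Section 3]{BC}, which extends arguments of \AA dlandsvik and Nenashev. Let $G=\prod\mathrm{GL}_{n_i+1}$. It acts irreducibly on $U_X^*$.

\begin{lemma}\label{window}
For any Segre-Veronese variety $X$, let $L\subseteq U_X^*$ have dimension $\lambda>0$. Then $i$ general translates of $L$ are independent if $i\leq N/\lambda-\lambda$, and they span $U_X^*$ if $i\geq N/\lambda+\lambda$.
\end{lemma}

\begin{proof}
Let $W_i$ be the sum of $i$ general translates, and let $a_i$ be the dimension of its intersection with a further one. Suppose that $0<a_i=a_{i+1}$. Exchanging the $i$ translates one at a time shows that this intersection does not depend on them. The intersection of all general $W_i$ is then a non-zero submodule, so $W_i=U_X^*$. Hence, if $i_0$ is the largest number of independent translates, $W_{i_0+\lambda}=U_X^*$. This gives $i_0\leq N/\lambda\leq i_0+\lambda$.
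\end{proof}

\begin{lemma}\label{rado}
Let $W,L_1,\dots,L_h$ be subspaces of a vector space. Assume that the dimension of $(W+\sum_{i\in S}L_i)/W$ is a function $\rho(|S|)$ of $|S|$. Then $e$ general vectors from each $L_i$ span a space of dimension $\min\{eh,\rho(h)\}$ modulo $W$.
\end{lemma}

\begin{proof}
By Rado's theorem \cite{Ra}, that dimension is the minimum of $\rho(i)+e(h-i)$ for $0\leq i\leq h$. Submodularity makes $\rho$ concave, so the minimum is attained at an endpoint.
\end{proof}

\section{Computing the dimension of the limit systems}

\subsection{A linear factor}
The cuspidal cubic $E$ has trivial dualizing sheaf and $\operatorname{Pic}^0E\cong\cc$. For coprime rank and degree, it carries exactly one stable vector bundle with each given determinant \cite{BD,BDG}. Taking direct sums, we get semistable bundles of every rank and degree.

An \emph{elementary modification} of a bundle at a smooth point $z$ is the kernel of a surjection onto $\cc_z$.

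\begin{lemma}\label{semistable}
Let $\Esh$ be a semistable vector bundle of slope $\mu$ on $E$. Let $\Vsh$ be a direct sum of line bundles of degrees greater than $\mu+1$, of the same rank as $\Esh$. Then $\Esh$ is obtained from $\Vsh$ by elementary modifications at distinct smooth points. Consequently the general modification of $\Vsh$ of slope $\mu$ is semistable.
\end{lemma}

\begin{proof}
Let $L$ be a summand of $\Vsh$, and let $z\in E$ be any point. By Serre duality, $H^1(\Esh^*\otimes L\otimes\mathfrak m_z)$ is dual to $\Hom(\mathfrak m_z,\Esh\otimes L^{-1})$. This vanishes because $\mu-\deg L<-1$. Thus $\Esh^*\otimes\Vsh$ is globally generated. By Bertini's theorem, a general map $\Esh\to\Vsh$ is an isomorphism at the cusp and its determinant has simple zeros. The last claim follows because semistability is open.
\end{proof}

\begin{proposition}\label{genusone}
Let $p>0$ and $k\geq m$. Let $\Vsh$ be a direct sum of $n$ line bundles on $E$, each of degree greater than $p/n+1$, with $\deg\Vsh=p+k$. Then the elements of $\cc^m\otimes H^0(\Vsh)$ singular at $k$ general points of $\pp^{m-1}\times\pp(\Vsh)$ form a space of dimension $\max\{mp-kn,0\}$.
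\end{proposition}

\begin{proof}
The $i$-th point consists of a point $z_i\in E$ together with functionals on $\cc^m$ and on $\Vsh_{z_i}$. These define modifications $\Fsh\subset\Osh_E^m$ and $\Esh\subset\Vsh$, of degrees $-k$ and $p$. In bases adapted to the functionals, a section is an $m\times n$ matrix. It is singular at the $i$-th point exactly when its first row and first column vanish at $z_i$ and their common entry vanishes twice. So the space in question is
\[
 H^0(\Fsh\otimes\Esh)=\Hom(\Fsh^*,\Esh).
\]
Moreover $H^1(\Fsh\otimes\Esh)=\Hom(\Esh,\Fsh^*)^*$ and $\chi(\Fsh\otimes\Esh)=mp-kn$.

By Lemma~\ref{semistable}, $\Esh$ is semistable, and so is $\Fsh$ if $k>m$. If $k=m$, then $\Fsh=\bigoplus\Osh_E(-z_i)$ is semistable too. When $p/n\neq k/m$, one of the two Hom spaces vanishes and we are done.

Suppose that $p/n=k/m=\alpha/\beta$ in lowest terms. For a set $S$ of $\alpha$ indices, let $\Gsh_S$ be the stable bundle of rank $\beta$ with determinant $\Osh_E(\sum_{i\in S}z_i)$. These bundles are twists of a single one, so they vary algebraically with the $z_i$. We claim that $\Hom(\Gsh_S,\Esh)=0$ for general points.

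By semicontinuity and symmetry, one example with one $S$ is enough. Choose a stable bundle $\Esh_0$ of rank $\beta$ and degree $\alpha$ with $(\det\Esh_0)^{(m+n)/\beta}\not\cong\det\Vsh$. Lemma~\ref{semistable} realizes $\Esh=\Esh_0^{\oplus n/\beta}$ as a modification of $\Vsh$. Then $\Osh_E(\sum z_i)\not\cong(\det\Esh_0)^{m/\beta}$, so some $\Gsh_S$ is not isomorphic to $\Esh_0$. This proves the claim.

Finally, divide the indices into sets $S$ of size $\alpha$, and split $\cc^m$ into corresponding summands of dimension $\beta$. Specialize the functionals on $\cc^m$ to general functionals on these summands. Then $\Fsh^*$ becomes $\bigoplus\Gsh_S$, and $\Hom(\Fsh^*,\Esh)=0$.
\end{proof}

We combine this with the specialization to coordinate subspaces of \cite{AOP}.

\begin{proposition}\label{transfer}
In the notation of Section 1, write $k=qm+k_1\leq s$ with $q\geq0$ and $k_1\geq m$, and suppose that $p_1:=p-qn>0$. Let $R\subset Y$ be a ribbon of length $p_1+k_1$ and of order greater than $p_1/n+1$. If $R$ and $q$ general double points impose independent conditions on $U_Y$, then $\Phi_{m,k}$ has maximal rank.
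\end{proposition}

\begin{proof}
Set aside the first $k_1$ points. Among the other vectors $v_i$, specialize $q$ to each coordinate vector of $\cc^m$. The conditions not set aside then say that $f_\nu\in\Sigma_\nu$ for every $\nu$. Here $\Sigma_\nu\subseteq U_Y$ is defined by $q$ general double points and $s-k_1-q$ general simple points. Since
\[
 u-(p_1+k_1)-q(n+1)=s-k_1-q,
\]
each $\Sigma_\nu$ maps isomorphically to $\Osh_R$. By Lemma~\ref{limit}, $\bigoplus\Sigma_\nu$ degenerates to $\cc^m\otimes H^0(\Vsh)$. Imposing the first $k_1$ double points and using Proposition~\ref{genusone}, we get
\[
 \dim\ker\Phi_{m,k}\leq\max\{mp_1-k_1n,0\}=\max\{mp-kn,0\}.\qedhere
\]
\end{proof}

\subsection{A quadratic factor}
We identify quadrics in $m\geq2$ variables with symmetric bilinear forms. A form of bi-degree $(b-1,2)$ on $\pp^1\times\pp^{m-1}$ is then a symmetric matrix $F(t)$ of polynomials of degree less than $b$.

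\begin{lemma}\label{block}
\begin{enumerate}
\item Let $b$ be even. Take at most $bm/2$ double points, general except that some disjoint pairs $(t,v),(t,v')$ have the same $t$. For each pair add the condition $F'(t)(v,v')=0$. The rank of all these conditions is $m+1$ times the number of points.
\item On a space of such forms of dimension greater than $bm$, the vanishing of $F(t)$ on $\langle v,v'\rangle$ imposes three conditions, for general $t,v,v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Specialize the $v$'s to coordinate vectors in cyclic order, with the members of each pair consecutive. Each coordinate vector is used at most $b/2$ times. Every entry of $F$ then receives at most $b$ Hermite interpolation conditions. These are independent, and there are $m+1$ of them per point in total.

(2) For general $t$, the quadrics $F(t)$ span a space of dimension greater than $m$. If the claim failed, the rational map they define would send a general line into a line. Its image would contain its secant lines, and so would be a linear space of dimension at least $m$. This is impossible for an image of $\pp^{m-1}$.
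\end{proof}

\begin{lemma}\label{triangle}
On $\pp^2\times\pp^{m-1}$ in bi-degree $(1,2)$, $3k$ general double points impose independent conditions if $k=\lfloor(m-1)/2\rfloor$. No non-zero form is singular at them if $k=\lceil m/2\rceil$.
\end{lemma}

\begin{proof}
Write $F=\sum z_iF_i$, with indices modulo $3$. For each $i$ take $k$ points $(e_i+\epsilon\lambda e_{i+1},v)$, with distinct numbers $\lambda$ and general vectors $v$ spanning a subspace $V_i$. The conditions include $(F_i+\epsilon\lambda F_{i+1})(v,\cdot)=0$. Subtracting them in pairs, we find in the limit that
\[
 F_i(V_i,\cdot)=0,\qquad F_{i+1}|_{V_i}=0,\qquad F_{i+2}(v,v)=0\ \text{for these $k$ vectors}.
\]
These are $k(m+2)$ conditions for each $i$. Thus each $F_i$ is a quadric in $m-k$ variables that vanishes on the image of a general $k$-dimensional subspace and at $k$ general points. The conditions are independent if $m-k\geq k+1$, and they force $F_i=0$ if $m-k\leq k$.
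\end{proof}

\section{The proof of the Classification Theorem}

The systems in the range \eqref{range} are special, of the stated dimension, by Proposition~\ref{special} below. We show that there are no others. Order the factors so that $n_1$ is the largest dimension; then $D\leq2rn_1$. If $d_1\geq3$, then \eqref{size} gives $N\geq60D^3$. So the following three cases cover everything.

\subsection{The case $N\geq60D^3$}
Take the cusp of Lemma~\ref{full} on $X$, with coordinates as in Section~\ref{ribbons}. Put $\mathfrak a=(\xi,\eta)^2+(x_3,x_4,\dots)$. Let $\Delta\supset\Delta_0$ be the schemes defined by $\mathfrak a^2$ and $\mathfrak a^2+(\xi,\eta)^3$, of lengths $3D+1$ and $3D-3$. They lie in a ribbon of order $3$, so each imposes independent conditions on $U_X$. The scheme $\Delta_0$ contains a double point.

Let three non-collinear points of the $(\xi,\eta)$-plane tend to the origin by scaling; compare \cite{Ga}. The vanishing of $\partial f/\partial x_l$ at the three points tends to its vanishing to order two in the plane. The three double points of the plane impose independent conditions on cubics, and the only cubic singular at them is their triangle. So the limit conditions are those of $\Delta_0$, together with the three conditions saying that the cubic term of $f$ in $\xi,\eta$ is a multiple of the leading form of the triangle. That form is a general binary cubic. Therefore three double points specialize to a translate of $\Delta_0$ and three general conditions among those of the same translate of $\Delta$.

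Let $s$ be critical and $h=\lfloor s/3\rfloor$, so that $|h-N/(3D)|<1$. Since $N\geq60D^3$,
\[
 h+2\leq\frac N{3D-3}-(3D-3),\qquad h\geq\frac N{3D+1}+(3D+1).
\]
Let $W$ be spanned by the conditions of $h$ general translates of $\Delta_0$ and of $s-3h$ general double points. By Lemma~\ref{window}, $\dim W=sD-3h$, and the conditions of the corresponding translates of $\Delta$ span $U_X^*$. By Lemma~\ref{rado} with $e=3$, the limit conditions have rank $\min\{sD,N\}$. So $\ls$ is non-special.

\subsection{The case $d_1=1$}
Write $X=\pp^{m-1}\times Y$ with $m=n_1+1$. Then $2\leq n\leq(r-1)(m-1)$. If $m\geq u-n$, the theorem follows from Proposition~\ref{special}. So assume $m<u-n$. We first verify the independence required in Proposition~\ref{transfer}.

\begin{lemma}\label{room}
Let $R\subset Y$ be a ribbon of length $\omega\leq2cn$ on the cusp of Lemma~\ref{full}, and let $q\leq u/(m+n)$. Then $R$ and $q$ general double points impose independent conditions on $U_Y$.
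\end{lemma}

\begin{proof}
The order of $R$ is less than $2c$, so $\ell\leq5c$ and $R$ alone imposes independent conditions.

Suppose first that $u\geq c^3n^2$. Then
\[
 \frac u{n+1}-q\geq\frac u{(n+1)(r+1)}\geq\omega+n+1,
\]
so $q+\omega$ general double points are independent by Lemma~\ref{window}. For $i\leq q+\omega$, let $\delta(i)$ be the dimension of the space of conditions shared by $R$ and $i$ general double points. By submodularity $\delta$ is convex. Also $\delta(0)=0$ and $\delta\leq\omega$. If $\delta(q)>0$, then $\delta(q+\omega)>\omega$, which is absurd.

Suppose now that $u<c^3n^2$, and let $a$ be the largest dimension of a factor of $Y$. Then $u<c^5a^2$, so this factor is linear by \eqref{size}. Write $Y=\pp^a\times Z$ and $u'=\dim U_Z<c^5a$. Since $m,n\geq a+1$, we have
\[
 q\leq u'/2,\qquad q':=\lceil q/(a+1)\rceil\leq c^5.
\]
Let $\Omega$ be the schematic image of $R$ in $Z$. The subring $\Osh_\Omega\subseteq\Osh_R$ is generated by $\dim Z$ elements of the form $\gamma(\xi,\eta)+\nu$ with $\nu\in I$. In $\Osh_R$ we have $I^2=0$, the subring generated by $\xi,\eta$ has length at most $2\ell$, and each ideal $(\nu)$ has length at most $\ell$. So $\Omega$ has length at most $\ell(\dim Z+2)$.

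We claim that the conditions of $q'$ general double points of $Z$ are independent modulo those of $\Omega$.

In case (A), the image of $U_Z$ in each of these local schemes is spanned by polynomials of degree at most $\ell$ in the $i$-th factor. Multiplying them by Hermite interpolation polynomials in $\xi$, of degree less than $\ell+2q'$, separates the schemes. This is allowed because $2\ell+2q'\leq d_i$.

In case (B), choose $g$ disjoint triples of factors of $Z$ on which the cusp is constant. The conditions of $\Omega$ concern only monomials that involve at most one of these $3g$ factors. For each non-empty union $S$ of triples, take a torus-fixed point that differs from the origin exactly in the factors of $S$. A double point there prescribes coefficients of monomials whose set of factors, among the $3g$, differs from $S$ in at most one element. All these sets of monomials are disjoint, and $2^g-1\geq q'$. The claim follows.

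Now specialize the $q$ points of $Y$ to lie over the coordinate points of $\pp^a$, at most $q'$ over each. The conditions split over the $a+1$ summands $U_Z$ of $U_Y$. Each summand receives at most $q'$ general double points and at most $q$ general simple points. By \eqref{big},
\[
 (\ell+q')(\dim Z+2)+q\leq u'.
\]
So in each summand these conditions are independent modulo those of $\Omega$. Hence the $q$ double points are independent, and the forms singular at them still map onto $\Osh_R$.
\end{proof}

Let $s$ be critical. From $m<u-n$ we get
\[
 s\geq m,\qquad n\leq p<\frac{un}{m+n}+1,\qquad |mp-sn|<m+n.
\]
Also $s\geq16n$ by \eqref{big}. We keep $s$ and $P$ fixed.

\begin{lemma}\label{piece}
Suppose that $m'\geq2$, $n/r<m'\leq64n$, $\max\{m',16n\}\leq k\leq s$ and $|m'p-kn|<m'+n$. Then $\Phi_{m',k}$ has maximal rank.
\end{lemma}

\begin{proof}
Put $T=\max\{m',16n\}$. Write $k=qm'+k_1$ with $T\leq k_1<T+m'$, and put $p_1=p-qn$. Then $k_1<128n$ and $|p_1/n-k_1/m'|<1$. Hence $p_1>0$, and
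\[
 \omega:=p_1+k_1\leq(128r+129)n\leq2cn,\qquad q\leq\frac{p-1}n<\frac u{m+n}.
\]
Moreover $p_1/n+2n+10<k_1/2+2n+11\leq k_1$, which means that $(p_1/n+2)(n+1)+8\leq\omega$. So a ribbon of length $\omega$ has order greater than $p_1/n+1$. Apply Lemma~\ref{room} and Proposition~\ref{transfer}.
\end{proof}

If $m\leq64n$, Lemma~\ref{piece} with $(m',k)=(m,s)$ shows that $\ls$ is non-special.

Otherwise write $m=\sum m_\nu$, where $16n\leq m_\nu<32n$ and all but one of the $m_\nu$ equal $16n$. Since $m_\nu\leq m/2$,
\[
 m_\nu\leq\frac{m_\nu p}n<\frac{s+m/n+1}2\leq s.
\]
So Lemma~\ref{piece} applies with $m'=m_\nu$ and $k$ the floor or the ceiling of $m_\nu p/n$. Split $\cc^m=\bigoplus\cc^{m_\nu}$ and specialize the vectors $v_i$ into the summands. The map $\Phi$ becomes the direct sum of the maps for the $m_\nu$. All but one of the numbers $m_\nu p/n$ are integers, so their floors add up to $\lfloor mp/n\rfloor$ and their ceilings to $\lceil mp/n\rceil$. Hence $\Phi_{m,s}$ is surjective if $sn\leq mp$ and injective if $sn\geq mp$. Again $\ls$ is non-special.

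\subsection{The case $d_1=2$ and $N<60D^3$}
Write $X=\pp^{m-1}\times Y$ with $m=n_1+1$, and put $M=\binom{m+1}2$. Here $n\geq2$. Since $D\leq rm$, we have $u<120r^3m$, and \eqref{big} gives $n\leq m$. Let $s$ be critical, and put $j=c^3$ and $h=8nm$. Then
\begin{equation}\label{sbounds}
 c^5nm\leq s\leq jM/2,\qquad |N-sD|<2m.
\end{equation}

By Lemmas~\ref{full} and~\ref{scroll}, we may replace $Y$ by a rational scroll. In homogeneous fibre coordinates the forms become
\[
 F=\sum_{l=1}^nx_lF_l(t),\qquad \deg F_l<a_l,
\]
where the $F_l$ are symmetric matrices. We take $a_l=j$ for $l\geq3$, and $a_2=j$ or $j+1$ according as $u$ is even or odd. Then $a_1$ is even.

Let $2h$ of the points collide in pairs $(v,y)$, $(v',y+\epsilon\zeta)$, where $\zeta\in T_yY$. The limit conditions of a pair include those of the double points $(v,y)$ and $(v',y)$, which have the condition $F(y)(v,v')=0$ in common. They also include
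\begin{equation}\label{extra}
 \partial_\zeta F(y)(v,v')=0,
\end{equation}
which is linear in the free parameter $\zeta$. By Lemma~\ref{rado} with $e=1$, it is enough to prove the following for $h$ general pairs and $s-2h$ general points.
\begin{itemize}
\item[(i)] Without \eqref{extra}, the conditions have rank $sD-h$.
\item[(ii)] With \eqref{extra} for all $\zeta$ at every pair, they force $F=0$.
\end{itemize}
We prove each statement by a specialization.

Put $s_l$ points on the curve $x=e_l$, for $1\leq l\leq n$, with all the pairs on the curve $x=e_1$. Such a point imposes a double point of $\pp^1\times\pp^{m-1}$ on $F_l$, and a simple point on every other $F_{l'}$.

If $u$ is even, put $s_0=\varepsilon_0=0$ and $b_l=a_l$.

If $u$ is odd, put a further $s_0$ points on the surface $x_3=\dots=x_n=0$. We take $s_0=3\lfloor(m-1)/2\rfloor$ for (i) and $s_0=3\lceil m/2\rceil$ for (ii). These points impose general simple points on $F_3,\dots,F_n$. To treat $F_1+x_2F_2$, let them tend to $t=x_2=0$ by scaling. The terms of degree at most one in $t,x_2$ make up a form of bi-degree $(1,2)$ on $\pp^2\times\pp^{m-1}$, and they have the lowest weights for this scaling. So by Lemma~\ref{triangle}, the limit imposes $s_0(m+2)$ independent conditions on these terms in (i), and forces them to vanish in (ii). We may therefore assume that these terms are zero. After division by $t^2$ and $t$, the matrices $F_1$ and $F_2$ have degrees less than $b_1=a_1-2$ and $b_2=j$. Put $b_l=j$ for $l\geq3$ and $\varepsilon_0=3M-s_0(m+2)$; then $|\varepsilon_0|\leq5m$.

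In both cases all $b_l$ are even, and the remaining conditions split over the $F_l$. The matrix $F_l$ receives $s_l$ double points and $\sigma_l$ simple points, where $\sigma_l=s-s_l-s_0$ for $l\leq2$ and $\sigma_l=s-s_l$ for $l\geq3$. Put
\[
 \varepsilon_l=b_lM-(m+1)s_l-\sigma_l,\qquad\text{so that}\qquad\sum_{l=0}^n\varepsilon_l=N-sD.
\]
Raising $s_l$ by one lowers $\varepsilon_l$ by $m$. For $l\geq2$ choose $s_l$ with $7m\leq\varepsilon_l<8m$, and let $s_1$ be the number of points left. By \eqref{sbounds},
\[
 jm/5\leq s_l\leq jm\quad(l\geq2),\qquad s_1>jm+3h,\qquad -h\leq\varepsilon_1\leq0.
\]
In particular $\sigma_1\geq h$. Thus $\sigma_l+\varepsilon_l\geq0$, that is, $s_l\leq b_lm/2$, for every $l\geq1$.

Consider $F_1$. Its double points have full rank by Lemma~\ref{block}(1), provided we include \eqref{extra} for $\zeta=\partial_t$. Its simple points are general. In (i) the $h$ conditions \eqref{extra} are omitted, and the others are independent because $\varepsilon_1+h\geq0$. In (ii) we get $F_1=0$ because $\varepsilon_1\leq0$.

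Consider $F_l$ with $l\geq2$. Its double points are independent by Lemma~\ref{block}(1), and they leave a space of dimension at least $s_1>jm+3h$. In (ii), each pair forces $F_l(t)$ to vanish on $\langle v,v'\rangle$, by \eqref{extra} for $\zeta=\partial_{x_l}$. In (i) it imposes two of these three conditions. By Lemma~\ref{block}(2), the conditions of the $h$ pairs are independent. The remaining simple points are general. So in (i) all the conditions are independent because $\varepsilon_l\geq0$, and in (ii) we get $F_l=0$ because $\varepsilon_l\leq h$.

This proves (i) and (ii), and with them Theorem~\ref{main}. \qed

\section{Special linear systems}

In this section there is no hypothesis on the multi-degree. The unbalanced systems are known from \cite{CGG1,CGG2}; we include the computation that we used.

\begin{proposition}\label{special}
Let $X=\pp^{m-1}\times Y$, with the first factor of degree one. In the range \eqref{range}, $\ls$ is special of dimension $(m-s)(u-s)-1$. If $m\geq u-n$, then $\ls$ is non-special for every other $s$.
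\end{proposition}

\begin{proof}
If $s\geq u$, the system is empty. Let $s<u$. Projection from a general point of a variety lowers its dimension only if the variety is linear. So the projection of $Y$ from $s-1$ general points has dimension $\min\{p,n\}$, and this is the rank of each map $P\to T^*_{y_i}Y$.

If $s\leq m$, we may take the $v_i$ to be coordinate vectors, and we find
\[
 \dim\ker\Phi_{m,s}=mp-s\min\{p,n\}.
\]
This is the expected value if $p\geq n$. It equals $(m-s)p$ if $p<n$, and in that case $\ls$ is empty for all $s\geq m$. Finally, if $m\geq u-n$, then $p\geq n$ implies $s\leq m$.
\end{proof}

\subsection{Products with a line}
Over $\pp^1$, the computation of Proposition~\ref{genusone} produces special systems of arbitrarily large total degree. This shows why Theorem~\ref{secant} must exclude some products with a line. Examples of this kind appear in \cite{LP,AB,LMR}.

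\begin{proposition}
Let $X=\pp^1\times\pp^{a-1}\times\pp^{b-1}$ have multi-degree $(e,1,1)$. Then $\ls_X(2^s)$ is special if and only if neither $a$ nor $b$ divides $s$ and $\lfloor s/a\rfloor+\lfloor s/b\rfloor=e$.
\end{proposition}

\begin{proof}
As before, $\ls=\pp H^0(\Fsh\otimes\Esh(e))$, where $\Fsh$ and $\Esh$ are general modifications of $\Osh_{\pp^1}^a$ and $\Osh_{\pp^1}^b$ at $s$ points. Specializing the functionals to coordinates shows that the degrees of the summands of each bundle differ by at most one. The system is special exactly when $\Fsh\otimes\Esh(e)$ has a summand of degree at least $0$ and a summand of degree at most $-2$. This is the stated condition.
\end{proof}

For the two-factor products $\pp^1\times\pp^n$ we refer to \cite{BBC} and the references there. In large total degree, two families are left open: a line of degree $e$ times a variety of multi-degree $(1,1,1)$ or $(2,1)$.

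\end{document}
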